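# Mean Curvature Data for the Einstein Equation, Conjugate Variables, and Anderson's Genericity Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prescribing the conformal class and the mean curvature of the boundary makes the Einstein equation on a compact manifold an elliptic boundary problem. M. Anderson conjectured that a generic solution is nondegenerate. We prove this in all dimensions $n\ge4$, for every Einstein constant, with no assumption on the topology. The argument has three parts. The first sets up the elliptic problem and its conjugate boundary data. The second removes, by a small perturbation, all infinitesimal deformations with zero Cauchy data. The third shows that any remaining persistent degeneracy would move the conjugate data along a straight line, which the Gauss equation forbids.

## 1. Introduction

Our aim is to show that the natural boundary problem for Einstein metrics is locally well posed at a generic solution. Let $M$ be a compact, connected $n$-manifold with nonempty boundary $\Sigma$, and fix $\lambda\in\mathbb R$. Let $\mathcal E$ be the set of metrics that are smooth up to $\Sigma$ and satisfy
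$$\operatorname{Ric}_g=\lambda g, \tag{1.0.1}$$
with the $C^\infty$ topology. Put $\Pi(g)=([\gamma],H)$, where $[\gamma]$ is the conformal class of the induced metric on $\Sigma$ and $H$ is the mean curvature. Call $g\in\mathcal E$ *nondegenerate* if every solution $k$ of the linearization of (1.0.1) with $\Pi'(k)=0$ is a Lie derivative $\mathcal L_Xg$ with $X|_\Sigma=0$. We prove that **for $n\ge4$ the nondegenerate metrics are open and dense in $\mathcal E$** (Theorem 4.1).

Our check of ellipticity uses an idea of Anderson, Katsuda, Kurylev, Lassas and Taylor [AKKLT]. In harmonic coordinates the Ricci equation is elliptic, and they observed that the mean curvature supplies a Neumann condition for the normal component of the metric. They used this for boundary regularity, geometric convergence and an inverse spectral problem. Anderson [An1] later showed that (1.0.1) is not elliptic with Dirichlet data, but is elliptic with the data $\Pi(g)$. These data have since been used for the Ricci flow [Gi], in Euclidean gravity [Wi], [LSW], and in stability questions [Jo].

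When $\pi_1(M,\Sigma)=0$, the moduli space of solutions is a manifold on which $\Pi$ is Fredholm of index zero [An1]. Anderson conjectured that generic points are regular points of $\Pi$; see [An1], and [AH] for the formulation. The Sard–Smale theorem does not decide this, since it allows the image of $\Pi$ to have empty interior.

The closest earlier work is that of An and Huang [AH], who proved the conjecture for $n=3$. For $n>3$ they obtained results of the same type for Ricci-flat and negative Einstein metrics, under additional non-degeneracy conditions on the boundary. Theorem 4.1 needs no condition on the boundary and allows either sign of $\lambda$. It also dispenses with the hypothesis on $\pi_1(M,\Sigma)$, which cannot be dropped when $n=3$.

In §2 we develop the linear theory, one step of which uses the Neumann condition of [AKKLT]. We also record the variables conjugate to $\Pi(g)$. As in York's work [Yo] (see also [An2]), the variable conjugate to $H$ is the area element of $\Sigma$.

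In §3 we treat deformations with zero Cauchy data, which can occur when $\pi_1(M,\Sigma)\ne0$. Each of them gives a second order obstruction to deforming $g$, of the kind studied in [FMM] and [Ko]. We show that these obstructions have infinite index, and deduce that $g$ can be perturbed to an unobstructed metric. The device of combining Runge approximation with nearby singular solutions is borrowed from inverse problems [Is].

In §4 we prove the main theorem. A Lagrangian submanifold of a cotangent bundle whose projection has constant rank has affine fibers; this fact is classical (cf. [Ho], §21.2). We show that for $n\ge4$ such fibers are incompatible with the Gauss equation. Three auxiliary results used in §3 are proved in §5.

**Remark.** We use the following standard facts on elliptic boundary problems with smooth coefficients. They are Fredholm on the Sobolev spaces $H^s$, their kernels are smooth, and their ranges are the annihilators of finite dimensional spaces of smooth sections ([Ho], §20.1). Sufficiently regular solutions of nonlinear elliptic boundary problems with smooth data are smooth ([ADN]; [Mo], Chapter 6). Throughout, $s>n/2+4$ and $m=n-1$.

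## 2. The Einstein equation as a boundary problem

Let $\nu$ be the outward unit normal and $A=\nabla\nu$ the Weingarten map. Put $H=\operatorname{Tr}A$, and let $A^\circ$ be the trace-free part of $A$. With $S$ the scalar curvature, (1.0.1) is equivalent to the vanishing of
$$G(g)=\operatorname{Ric}_g-\tfrac12S_g\,g+\tfrac12(n-2)\lambda g .$$

Fix $g_0\in\mathcal E$, with boundary metric $\gamma_0$. Unlabelled operators refer to $g_0$, and primes denote derivatives at $g_0$. Put $L=G'$, $\delta=-\operatorname{div}$ and $\delta^*X=\frac12\mathcal L_Xg_0$. Diffeomorphism invariance and the Bianchi identity give
$$L\delta^*=0,\qquad \delta L=0. \tag{2.0.1}$$
The operator $\delta\delta^*$ with the Dirichlet condition is invertible, because a Killing field that vanishes on $\Sigma$ is zero.

We represent $\Pi(g)$ by
$$b(g)=(e,H),\qquad \gamma_0+e=m\gamma/\operatorname{Tr}_{\gamma_0}\gamma .$$
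Here $e$ is $\gamma_0$-trace-free, so $b(g)$ is a section of a fixed vector bundle over $\Sigma$. Write $(\cdot,\cdot)$ for the $L^2(\gamma_0)$ product of such sections. Define the *conjugate data* $p(g)$ by
$$\big(p(g),(\dot e,\dot H)\big)=\int_\Sigma\Big(\operatorname{Tr}\big(A^\circ(\gamma_0+e)^{-1}\dot e\big)+\kappa\dot H\Big)dS_\gamma,\qquad \kappa=\frac{2(m-1)}m .$$
In particular,
$$\gamma=w^{2/m}\gamma_0\ \Longrightarrow\ p(g)=(wA^\circ,\kappa w). \tag{2.0.2}$$

The conditions $b'(k)=p'(k)=0$ say that the first variations of $\gamma$ and $A$ vanish. We then say that $k$ has *zero Cauchy data*. This holds for $k=\delta^*X$ whenever $X|_\Sigma=0$. Set
$$K=K(g_0)=\{k: Lk=0,\ \delta k=0,\ b'(k)=0\},\qquad K_0=K_0(g_0)=\{k\in K:p'(k)=0\}.$$
Every $k$ can be made divergence-free by adding a unique $\delta^*X$ with $X|_\Sigma=0$. So $g_0$ is nondegenerate exactly when $K=0$.

**Theorem 2.1.** *Let $D=L+\delta^*\delta$. The boundary problem*
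$$Dk=f,\qquad \delta k|_\Sigma=\eta,\qquad b'(k)=\beta \tag{2.0.3}$$
*is elliptic, with kernel $K$. It is solvable if and only if*
$$\int_M\langle f,v\rangle\,dV=(p'(v),\beta)+\int_\Sigma v(\eta,\nu)\,dS\qquad\text{for all }v\in K. \tag{2.0.4}$$

We first derive Green's formula and then check ellipticity. In §2.3 we pass to the nonlinear equation.

### §2.1: Green's formula

Consider the action
$$I(g)=\int_M\big(S_g-(n-2)\lambda\big)dV_g+\frac2m\int_\Sigma H\,dS_\gamma .$$
If the coefficient $2/m$ is replaced by $2$, the first variation is the familiar expression
$$-\int_M\langle G(g),k\rangle\,dV-\int_\Sigma\langle A-H\gamma,k|_{T\Sigma}\rangle\,dS.$$
Subtracting the variation of $\kappa\int_\Sigma H\,dS$ cancels the terms containing $\operatorname{Tr}_\gamma k$. What remains, for any metric $g$, is
$$dI_g(k)=-\int_M\langle G(g),k\rangle_g\,dV_g-\big(p(g),db_g(k)\big). \tag{2.1.1}$$
The symmetry of the second derivative of $I$ at $g_0$ now gives
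$$\int_M\big(\langle Lk,v\rangle-\langle k,Lv\rangle\big)dV=(p'(v),b'(k))-(p'(k),b'(v)). \tag{2.1.2}$$
For $D$ in place of $L$, one adds to the right side the term
$$\int_\Sigma\big(v(\delta k,\nu)-k(\delta v,\nu)\big)dS. \tag{2.1.3}$$

The four quantities $b'(k)$, $p'(k)$, $k(\nu,\cdot)$ and $\delta k|_\Sigma$ can be prescribed independently. Indeed, the first component of $b'(k)$, the second component of $p'(k)$, and $k(\nu,\cdot)$ together determine $k|_\Sigma$. Up to terms depending only on $k|_\Sigma$, the remaining components are nonzero multiples of the components of $\nabla_\nu k$.

### §2.2: Proof of Theorem 2.1

Suppose the symbol of $D$ at a real $\xi\ne0$ annihilates $k$. Applying the symbol of $\delta$ and using (2.0.1), we get $k(\xi,\cdot)=0$. The symbol of the linearized Ricci tensor then gives $|\xi|^2k+(\operatorname{Tr}k)\,\xi\otimes\xi=0$, so $k=0$. By orthogonal invariance, the determinant of the symbol is a nonzero multiple of a power of $|\xi|^2$.

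Freeze coefficients on the half-space $x^n>0$, and fix a nonzero tangential frequency. The decaying solutions of $Dk=0$ form a space of dimension $n(n+1)/2$, which is the number of boundary conditions. We must show that such a solution vanishes if it satisfies the homogeneous boundary conditions.

Since $\delta\delta^*(\delta k)=0$ and $\delta k$ vanishes at $x^n=0$, we have $\delta k=0$, and hence $Lk=0$. Solving a Dirichlet problem for the flat Laplacian, choose a decaying $X$ with $X|_{x^n=0}=0$ such that $h=k+\delta^*X$ is in harmonic gauge:
$$\partial_ih_{ij}=\tfrac12\partial_j\operatorname{Tr}h. \tag{2.2.1}$$
Then each $h_{ij}$ is harmonic, and $b'(h)=0$.

Let $a,c$ range over $1,\dots,m$. We have $H'(h)=\partial_ah_{an}-\frac12\partial_nh_{aa}$, so the case $j=n$ of (2.2.1) reads
$$\partial_nh_{nn}=-2H'(h)\quad\text{on }x^n=0.$$
This is the linearization of the Neumann condition in §2.1 of [AKKLT], and it gives $h_{nn}=0$. The condition on the conformal class gives $h_{ac}=u\delta_{ac}$ with $u$ harmonic. Now (2.2.1) becomes
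$$\partial_nh_{an}=\Big(\frac m2-1\Big)\partial_au,\qquad \partial_ah_{an}=\frac m2\,\partial_nu .$$
Eliminating $h_{an}$ gives $(m-1)\partial_a\partial_au=0$. Thus $u=0$ and $h=0$. Finally $\delta\delta^*X=-\delta k=0$, so $X=0$ and $k=0$. This proves ellipticity.

On $M$, suppose $Dk=f$ with $\delta f=0$ and $\delta k|_\Sigma=0$. Then $\delta\delta^*(\delta k)=0$, so
$$\delta k=0,\qquad Lk=f. \tag{2.2.2}$$
In particular the kernel of (2.0.3) is $K$.

Suppose a smooth triple $(v,\eta^*,\beta^*)$ annihilates the range. Testing with $k$ supported in the interior gives $Dv=0$. Then (2.1.2)–(2.1.3) and the independence of the four boundary quantities give
$$b'(v)=0,\quad \delta v|_\Sigma=0,\quad \beta^*=-p'(v),\quad \eta^*=-v(\nu,\cdot).$$
Conversely, each $v\in K$ gives such a triple. This proves (2.0.4). ∎

We note three consequences.

(i) The dimensions of $K(g)$ and $K_0(g)$ are upper semicontinuous on $\mathcal E$. These spaces are kernels of semi-Fredholm operators depending continuously on $g$.

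(ii) Let $Z=\{k\in H^s:Lk=0,\ \delta k=0\}$ and $\mathcal C=p'(K)$. Then $b'(Z)=\mathcal C^\perp$. An element $z\in Z$ is smooth when $b'(z)$ is, so smooth elements are dense in $Z$.

(iii) Let $\Gamma$ be the Green operator of $D$ with the homogeneous boundary conditions, taken to be zero on $K$. In the interior it is a classical pseudodifferential operator that inverts $D$ modulo smoothing operators. If $f$ is a distribution with compact support in the interior, $\Gamma f$ is smooth off $\operatorname{supp}f$, up to $\Sigma$. If also $\delta f=0$ and $f\perp K$, then $L\Gamma f=f$, by (2.2.2).

### §2.3: Reduction to finitely many equations

Write $\delta_0=\delta_{g_0}$. For $g$ near $g_0$ in $H^s$, set
$$F(g)=\big(G(g)+\delta_g^*\delta_0g,\ \delta_0g|_\Sigma\big).$$
Applying $\delta_g$ to the first component shows that $F(g)=0$ exactly when $G(g)=0$ and $\delta_0g=0$. Also $F'(k)=(Dk,\delta k|_\Sigma)$, which has kernel $Z$.

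**Proposition 2.3.1.** *There are smooth maps $z\mapsto g(z)=g_0+z+O(\|z\|^2)$ and $z\mapsto\Psi(z)\in K_0$, defined near $0\in Z$, such that*
$$F(g(z))=(\Psi(z),0).$$
*Every zero of $F$ near $g_0$ has the form $g(z)$, and $g(z)$ is smooth if $z$ is. Moreover $\Psi(0)=0$, $\Psi'(0)=0$, and for $v\in K_0$,*
$$\int_M\langle\Psi''(0)(z_1,z_2),v\rangle\,dV=Q_v(z_1,z_2):=\int_M\langle G''(z_1,z_2),v\rangle\,dV. \tag{2.3.1}$$

*Proof.* By (2.0.4), the range of $F'$ consists of the pairs $(f,\eta)$ with $\int_M\langle f,v\rangle=\int_\Sigma v(\eta,\nu)$ for all $v\in K_0$. So $K_0\times0$ is a complement to it. By (ii),
$$Z_1=\{k:b'(k)\in\mathcal C,\ k\perp K\}$$
is a complement to $Z$. Solve $F(g_0+z+y)=(\psi,0)$ for $(y,\psi)\in Z_1\times K_0$ by the implicit function theorem.

If $z$ is smooth, then $b'(g(z)-g_0)\in b'(z)+\mathcal C$ is smooth. So $g(z)$ solves an elliptic boundary problem with smooth data, and is smooth. To get (2.3.1), differentiate twice and use $\delta z_i=0$ and the description of the range of $F'$. ∎

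## 3. Removing the deformations with zero Cauchy data

When $K_0\ne0$, the equation $\Psi=0$ is a possible obstruction to deforming $g_0$. This section shows that it disappears after a perturbation.

**Theorem 3.1.** *If $n\ge4$, the set $\{g\in\mathcal E:K_0(g)=0\}$ is open and dense in $\mathcal E$.*

Openness follows from (i). Call $g$ *extendable* if $(M,g)$ is a compact domain in an Einstein manifold without boundary. Extendable metrics are dense in $\mathcal E$: pull back by embeddings of $M$ into its interior that tend to the identity. So throughout this section we assume that $g_0$ is extendable and that $0\ne v\in K_0$.

Let $\mathcal S$ be the space of all smooth solutions of $Lk=0$ on $M$. The form $Q_v$ in (2.3.1) is defined on $\mathcal S$ and has two invariance properties.

First, differentiating the Bianchi identity twice gives $\delta G''(k_1,k_2)=0$ for $k_i\in\mathcal S$. So $Q_v$ is unchanged if we add to $v$ a tensor $\delta^*X$ with $X|_\Sigma=0$.

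Second, diffeomorphism invariance gives $G''(\mathcal L_Yg_0,k)=-L(\mathcal L_Yk)$ for $k\in\mathcal S$ and any vector field $Y$. Hence $Q_v(\mathcal L_Yg_0,k)=0$, by (2.1.2).

We shall show that $Q_v$ has infinite negative index.

### §3.1: A tube with nontrivial monodromy

By Lemma 5.1.2, $v$ differs by some $\delta^*X$, with $X|_\Sigma=0$, from a tensor $h$ compactly supported in the interior. By Lemma 5.1.1, germs of solutions of $\mathcal L_Yg_0=h$ can be continued along all paths.

Start with the germ $Y=0$ at a point of $\Sigma$, and continue it along a path that ends on $\Sigma$. The result is the germ of a Killing field. Suppose this were always zero. Then continuation from $\Sigma$ would be independent of the path, and would define a global $Y$ vanishing near $\Sigma$. Since $\delta v=0$, this would force $v=0$. So some path produces a nonzero Killing field.

By general position, we may take this path to be an embedded arc that meets $\Sigma$ transversally and only at its ends. Let $U\times[0,1]$ be a tubular neighborhood, where $U$ is a closed $m$-ball and both end faces lie in $\Sigma$. Denote the last coordinate by $\tau$. By Lemma 5.1.1 there are a vector field $Y$ and a Killing field $X\not\equiv0$ on the tube such that
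$$h=\mathcal L_Yg_0,\qquad Y=0\ \text{ near }\tau=0,\qquad Y=X\ \text{ near }\tau=1 .$$

Choose $\theta\in C_0^\infty(\operatorname{int}U)$ equal to $1$ on an open ball $U_1$. For $\chi(\tau)$ equal to $0$ near $0$ and to $1$ near $1$, put
$$h_\chi=h-\mathcal L_{\theta(Y-\chi X)}\,g_0. \tag{3.1.1}$$
The field $\theta(Y-\chi X)$ has compact support in the interior, so $Q_v=Q_{h_\chi}$ on $\mathcal S$. On $U_1\times[0,1]$ we have $h_\chi=\mathcal L_{\chi X}g_0$, which vanishes wherever $\chi$ is locally constant. Thus the part of $\operatorname{supp}h_\chi$ that crosses this inner tube can be made as thin as we like, and placed at any height.

### §3.2: Singular solutions

**Lemma 3.2.1.** *There is a nonempty open set $\mathcal O\subset U_1\times(\frac13,\frac23)$ carrying distributions $k_q$, $q\in\mathcal O$, with the following properties.*

*(a) $k_q(x)$ is smooth in $(x,q)$ for $x\ne q$, up to $\Sigma$, and $f_q=Lk_q$ is supported at $q$.*

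*(b) For $q'\ne q$ put $R(q',q)=\langle f_{q'},\mathcal L_Xk_q\rangle$. Then $R$ is smooth, and for each $x\in\mathcal O$ there is a vector $\omega$ with $d\tau(\omega)>0$ such that, in the coordinates of the tube,*
$$|R(x-\varepsilon\omega,\,x+\varepsilon\omega)|\to\infty\quad\text{as }\varepsilon\to0 .$$

*Proof.* Fix an orthonormal frame on the tube. Let $W$ be the algebraic curvature tensor whose only nonzero components are $W_{ijij}=-W_{ijji}=c_{ij}=c_{ji}$, where
$$c_{12}=c_{34}=1,\qquad c_{13}=c_{24}=-1 .$$
This uses $n\ge4$. The tensor $W$ is trace-free. So $W(\xi)_{ik}=W_{ijkl}\xi_j\xi_l$ is trace-free and annihilates $\xi$.

At the complex null vector $\xi=(1,\sqrt{-1},0,\dots,0)$, the nonzero diagonal entries of $W(\xi)$ are $-1,1,-1,1$, and $W(\xi)_{12}=W(\xi)_{21}=-\sqrt{-1}$. The polynomial $|W(\xi)|^2=\sum_{i,k}W(\xi)_{ik}^2$ therefore equals $2$ there. Hence it is not divisible by $|\xi|^2$.

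Let $a$ be a homogeneous harmonic polynomial of degree $N$, viewed as a symmetric tensor. Define
$$P_ak=\big\langle a\otimes W,\ (\nabla^N\mathrm{Rm})'(k)\big\rangle .$$
Its principal symbol is a nonzero constant times $a(\xi)\langle W(\xi),k\rangle$.

The value of $P_a(\mathcal L_Yg_0)=\langle a\otimes W,\mathcal L_Y\nabla^N\mathrm{Rm}\rangle$ at a point $x$ depends only on the 1-jet of $Y$ at $x$. So the requirements
$$P_a(\mathcal L_Yg_0)(x)=0\ \text{ for all }Y,\qquad P_ak(x)=0\ \text{ for all }k\in K$$
impose at most $n+n^2+\dim K$ linear conditions on $a$. For large $N$ they have nonzero solutions. On an open set $\mathcal O$ where these conditions have constant rank, we can choose a smooth, nowhere zero solution $a=a_x$. Shrinking $\mathcal O$, we may also assume that $X\ne0$ on it.

Let $P$ be the resulting differential operator on $\mathcal O$, and define $f_q$ by $\langle f_q,k\rangle=Pk(q)$. Then $\delta f_q=0$ and $f_q\perp K$. By (iii), $k_q=\Gamma f_q$ satisfies (a).

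Off the diagonal, $R$ is the kernel of the pseudodifferential operator $P\mathcal L_X\Gamma P^*$. The symbol of $D$ acts on $W(\xi)$ as multiplication by $\frac12|\xi|^2$. So the principal symbol of this operator is a nonzero constant times
$$\langle X,\xi\rangle\,a_x(\xi)^2\,|W(\xi)|^2\,|\xi|^{-2}. \tag{3.2.1}$$
The polynomial $|\xi|^2$ is irreducible and divides none of the factors in the numerator. So (3.2.1) is not a polynomial, and its inverse Fourier transform $\Phi_x$ is not supported at the origin.

Away from the origin, $\Phi_x$ is real analytic and homogeneous of degree $-n-2N-3$. Hence $\Phi_x(-2\omega)\ne0$ for some $\omega$ with $d\tau(\omega)>0$. By the kernel expansion for classical pseudodifferential operators ([Ta], Chapter 7, §2),
$$R(x-\varepsilon\omega,x+\varepsilon\omega)=\varepsilon^{-n-2N-3}\big(c\,\Phi_x(-2\omega)+o(1)\big),\qquad c\ne0 .$$
This proves (b). ∎

### §3.3: The index of the obstruction

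**Proposition 3.3.1.** *For every $r$, the form $Q_v$ is negative definite on some $r$-dimensional space of smooth elements of $Z$.*

*Proof.* By the second invariance property, it suffices to find such a subspace of $\mathcal S$.

For $\tilde h$ compactly supported in the interior, let $T(k_1,k_2;\tilde h)$ be the second derivative at $g_0$ of $g\mapsto\int\langle G(g),\tilde h\rangle_g\,dV_g$. It is continuous in the 2-jets of $k_1,k_2$ on $\operatorname{supp}\tilde h$, and it equals $Q_{\tilde h}$ on $\mathcal S$.

If $V$ is a vector field compactly supported in the interior, then $\int\langle G(g),\mathcal L_Vg\rangle_g\,dV_g=0$ for every $g$. Differentiating twice gives
$$T(k_1,k_2;\mathcal L_Vg_0)=-\langle Lk_1,\mathcal L_Vk_2\rangle-\langle Lk_2,\mathcal L_Vk_1\rangle. \tag{3.3.1}$$
By mollification, this remains true for distributions whose singular supports are disjoint on $\operatorname{supp}V$ and miss $\operatorname{supp}\mathcal L_Vg_0$.

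Choose distinct points $x_1,\dots,x_r\in\mathcal O$ at the same height $\tau_0$, with vectors $\omega_i$ as in Lemma 3.2.1. Put
$$q_i^\pm=x_i\pm\varepsilon\omega_i,\qquad k_i^\pm=k_{q_i^\pm}.$$
Let $h_-$, $h_0$, $h_+$ be the tensors (3.1.1) for three functions $\chi_-,\chi_0,\chi_+$. We take $\chi_-$ and $\chi_+$ independent of $\varepsilon$, rising from $0$ to $1$ within $(\frac18,\frac14)$ and $(\frac34,\frac78)$ respectively. We let $\chi_0$ rise within an interval about $\tau_0$ so short that it separates all the $q_i^-$ from all the $q_i^+$.

The tensors $h_\pm$ vanish on $\mathcal O$. Hence every $T(k_i^\pm,k_l^\pm;h_\pm)$, for any choice of the three signs, is $O(1)$ as $\varepsilon\to0$.

Now $h_--h_0=\mathcal L_Vg_0$ with $V=\theta(\chi_--\chi_0)X$. This field equals $X$ near each $q_l^-$ and vanishes near each $q_i^+$. By (3.3.1),
$$T(k_i^+,k_l^+;h_0)=O(1),\qquad T(k_i^+,k_l^-;h_0)=R(q_l^-,q_i^+)+O(1).$$
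Comparing $h_0$ with $h_+$ in the same way gives $T(k_i^-,k_l^-;h_0)=O(1)$.

The term $R(q_l^-,q_i^+)$ is bounded for $i\ne l$, and tends to infinity in absolute value for $i=l$. Put $u_i=k_i^+\pm k_i^-$, with the sign chosen so that $T(u_i,u_i;h_0)\to-\infty$. The off-diagonal entries $T(u_i,u_l;h_0)$ stay bounded. So we can fix $\varepsilon$ for which this matrix is negative definite.

Each $q_i^+$ can be joined to $\Sigma$ by moving up the tube, and each $q_i^-$ by moving down, without meeting $\operatorname{supp}h_0$. By Lemma 5.2.1, the 2-jets of the $u_i$ on $\operatorname{supp}h_0$ are uniform limits of 2-jets of elements of $\mathcal S$. Sufficiently good approximants span the required subspace. ∎

### §3.4: Proof of Theorem 3.1

Given a neighborhood of $g_0$ in $\mathcal E$, take $s$ so large that it contains all elements of $\mathcal E$ sufficiently close to $g_0$ in $H^s$.

Proposition 3.3.1 holds for every nonzero $v\in K_0$. So Lemma 5.3.1 applies to $\Psi''(0)$ on the smooth elements of $Z$. It gives a finite dimensional space $E$ of such elements, and a zero $z_*\in E$ of the map $z\mapsto\Psi''(0)(z,z)$ on $E$ at which the differential is surjective.

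The map $(t,z)\mapsto t^{-2}\Psi(tz)$ extends smoothly to $t=0$, where it equals $\frac12\Psi''(0)(z,z)$. The implicit function theorem gives $z_t\in E$, tending to $z_*$, such that for small $t\ne0$ we have $\Psi(tz_t)=0$ and $d\Psi$ is surjective at $tz_t$. Then $g=g(tz_t)$ is a smooth Einstein metric in the given neighborhood.

The range of $dF_g$ contains $K_0\times0$. By continuity, $dF_g(Z_1)$ is a complement to $K_0\times0$. So $dF_g$ is surjective.

Let $u\in K_0(g)$, and solve $dF_g(k)=(u,0)$. Then
$$\int_M|u|_g^2\,dV_g=\int_M\big\langle dG_g(k)+\delta_g^*\delta_0k,\ u\big\rangle_g\,dV_g=0.$$
The first term vanishes by (2.1.2) at $g$. The second vanishes because $\delta_gu=0$ and $\delta_0k|_\Sigma=0$. Hence $K_0(g)=0$. ∎

## 4. Anderson's conjecture

We now come to the main result.

**Theorem 4.1.** *Let $M$ be a compact, connected manifold of dimension $n\ge4$ with nonempty boundary, and let $\lambda\in\mathbb R$. The nondegenerate metrics form an open dense subset of $\mathcal E$.*

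*If $g_0$ is nondegenerate, then all smooth data sufficiently close to $b(g_0)$ in $H^{s-1/2}\times H^{s-3/2}$ are the data of a metric in $\mathcal E$. This metric is unique in an $H^s$ neighborhood of $g_0$, up to diffeomorphisms fixing $\Sigma$ pointwise.*

In §4.1 we find what a persistent kernel would imply for the conjugate data. In §4.2 we show that this cannot happen.

### §4.1: Affine fibers

**Proposition 4.1.1.** *Suppose $K_0(g_0)=0$, and $\dim K(g)\ge\dim K(g_0)$ for all $g\in\mathcal E$ near $g_0$. Then for each $v\in K$ there are Einstein metrics $g_t$, defined for small $|t|$, with*
$$b(g_t)=b(g_0),\qquad p(g_t)=p(g_0)+t\,p'(v). \tag{4.1.1}$$

*Proof.* Take $s$ large enough that the hypothesis holds on an $H^s$ neighborhood. Since $K_0=0$, Proposition 2.3.1 shows that the zeros of $F$ near $g_0$ form a manifold $\mathcal N$ with tangent space $Z$ at $g_0$. Smooth metrics are dense in $\mathcal N$.

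By (ii), we may use as coordinates on $\mathcal N$ the projection $y$ of $b(g)-b(g_0)$ onto $\mathcal C^\perp$ and the projection $\zeta$ of $g-g_0$ onto $K$. In these coordinates
$$b=b(g_0)+y+\varphi(y,\zeta),\qquad \varphi\in\mathcal C,\qquad d\varphi(0,0)=0 .$$

At a smooth $g\in\mathcal N$, the tangent space is $\{k:dG_g(k)=0,\ \delta_0k=0\}$. Both $\delta_0\delta_g^*$ and $\delta_g\delta_g^*$ are invertible with the Dirichlet condition. So a change of gauge identifies the kernel of $db$ on this tangent space with $K(g)$.

In our coordinates, that kernel is $\ker\partial_\zeta\varphi\subset K$. The hypothesis therefore forces $\partial_\zeta\varphi=0$ at smooth points, and hence everywhere. Thus $b$ depends only on $y$.

By (2.1.1), $dI=-(p,db)$ on $\mathcal N$. So $I$ also depends only on $y$. Differentiating at $y=0$ in a direction $\dot y\in\mathcal C^\perp$ gives
$$(p(0,\zeta),\dot y)=-\partial_yI(0)\,\dot y .$$
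The right side is independent of $\zeta$. Hence $p(0,\zeta)-p(g_0)\in\mathcal C$.

The derivative at $0$ of the map $\zeta\mapsto p(0,\zeta)-p(g_0)$ is $p':K\to\mathcal C$. This is an isomorphism, because $K_0=0$. So the image of the map contains a neighborhood of $0$ in $\mathcal C$, which gives (4.1.1). ∎

### §4.2: The Gauss equation

**Lemma 4.2.1.** *Let $n\ge4$. Suppose the scalar curvature $S_0$ of $\gamma_0$ does not vanish identically on any component of $\Sigma$. If Einstein metrics $g_t$ satisfy (4.1.1), then $p'(v)=0$.*

*Proof.* By (2.0.2), the boundary metric and Weingarten map of $g_t$ satisfy
$$\gamma_t=w^{2/m}\gamma_0,\qquad w=1+tu,\qquad wA_t^\circ=\sigma_0+t\sigma_1,$$
where $p'(v)=(\sigma_1,\kappa u)$. The mean curvature $H$ is independent of $t$. The Gauss equation reads
$$S_{\gamma_t}=(n-2)\lambda+\frac{m-1}mH^2-\operatorname{Tr}(A_t^\circ)^2 .$$
Inserting the conformal transformation law for scalar curvature, we obtain
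$$\Theta_1(t)=(1+tu)^{2/m}\,\Theta_2(t), \tag{4.2.1}$$
where, with $\Delta=\operatorname{div}\operatorname{grad}$ for $\gamma_0$,
$$\Theta_1=S_0w^2-\kappa w\Delta w+\frac{(m-1)(m+2)}{m^2}|dw|^2,$$
$$\Theta_2=\Big((n-2)\lambda+\frac{m-1}mH^2\Big)w^2-\operatorname{Tr}(\sigma_0+t\sigma_1)^2 .$$
At each point of $\Sigma$, both $\Theta_1$ and $\Theta_2$ are polynomials in $t$.

Consider a point where $u\ne0$. By (4.2.1), $\Theta_1^m=(1+tu)^2\Theta_2^m$ as polynomials. If $\Theta_1\not\equiv0$, comparing orders of vanishing at $t=-1/u$ shows that $m$ divides $2$. But $m\ge3$, so $\Theta_1\equiv0$. Evaluating at $t=0$ and at $t=-1/u$ gives $S_0=0$ and $du=0$ at this point.

It follows that $d(u^2)=0$ on all of $\Sigma$, so $u$ is constant on each component. On a component where this constant is nonzero we would have $S_0\equiv0$, which is excluded. So $u=0$.

Now (4.2.1) says that $\operatorname{Tr}(\sigma_0+t\sigma_1)^2$ is independent of $t$. Since $\sigma_1$ is self-adjoint, $\sigma_1=0$. ∎

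### §4.3: Proof of Theorem 4.1

Openness follows from (i). To prove density, let $\mathcal U\subset\mathcal E$ be open and nonempty. It contains an extendable metric.

Move the boundary inside the extension by a small normal graph, whose value and differential vanish at one chosen point of each component of $\Sigma$. The Hessian of the graph changes $A$ at these points by arbitrary small symmetric tensors. The function $(\operatorname{Tr}A)^2-\operatorname{Tr}A^2$ is not constant on any open set of such tensors. So, by the Gauss equation, we can arrange that the scalar curvature of $\Sigma$ is nonzero at the chosen points.

This is an open condition. Shrinking $\mathcal U$, we may assume that every metric in $\mathcal U$ satisfies the hypothesis of Lemma 4.2.1. By Theorem 3.1, we may shrink $\mathcal U$ again so that $K_0(g)=0$ throughout $\mathcal U$.

Choose $g_0\in\mathcal U$ minimizing $\dim K(g)$. Proposition 4.1.1 and Lemma 4.2.1 give $p'(v)=0$ for all $v\in K(g_0)$. Hence $K(g_0)=K_0(g_0)=0$. This proves density.

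If $K(g_0)=0$, Theorem 2.1 shows that $(F,b)$ has invertible derivative at $g_0$. The inverse function theorem and elliptic regularity give existence, and uniqueness in the gauge $\delta_0g=0$.

Every metric $g$ near $g_0$ can be put in this gauge, as in [Eb]. One solves $\delta_{\psi^*g_0}g=0$ for a diffeomorphism $\psi$ fixing $\Sigma$ pointwise. The linearization in $\psi$ is the invertible operator $-2\delta\delta^*$, and $\psi_*g$ is in the required gauge. ∎

**Remark 1.** If $\pi_1(M,\Sigma)=0$, the path found in §3.1 cannot exist. Then $K_0=0$ for every extendable metric, and §§3.2–3.4 are not needed.

**Remark 2.** The density statement fails for $n=3$ without a topological hypothesis. Let $M$ be a flat 3-torus with a ball removed, and take $\lambda=0$. Every nearby element of $\mathcal E$ is again a flat torus with a region removed. Varying the lattice while keeping that region fixed gives nonzero elements of $K_0$.

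**Remark 3.** An Einstein metric of class $C^{j,\alpha}$ up to $\Sigma$, $j\ge2$, is smooth in interior harmonic coordinates [DTK]. Pushing the boundary inward shows that it is a limit of elements of $\mathcal E$ in $C^{j,\alpha'}$, for each $\alpha'<\alpha$. So for $n\ge 4$ it is also such a limit of nondegenerate metrics.

## 5. Auxiliary results

Here we prove the three facts used in §3. The first is a linear form of the unique continuation theorems of [AHe] and [Bi]. For extendable metrics it has a short proof, along the lines of [No]. The second follows Lax's duality proof of the Runge property [La]. The third is a case of a lemma of Agrachev and Sarychev [AS].

### §5.1: Unique continuation

**Lemma 5.1.1.** *Let $k$ be a smooth solution of $Lk=0$ on an open subset of an Einstein manifold $(\widetilde M,g_0)$. Then any germ of a solution of $\mathcal L_Yg_0=k$ has a unique continuation along each path in that subset. The result depends only on the homotopy class of the path.*

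*Proof.* The metric is real analytic in harmonic coordinates [DTK]. On a small coordinate ball, subtract a Lie derivative from $k$ so that $\delta k+\frac12d\operatorname{Tr}k=0$. This requires solving a Dirichlet problem for $\nabla^*\nabla-\lambda$, which is possible on small balls. Then $k$ satisfies a Laplace-type system with analytic coefficients, and so is analytic.

The equation $\mathcal L_Yg_0=k$ expresses $\nabla^2Y$ in terms of $Y$ and $\nabla k$. So $\mathbf y=(Y,\nabla Y)$ satisfies a linear system $\partial_i\mathbf y=B_i\mathbf y+\mathbf f_i$ with analytic coefficients.

Given a solution near one point of the ball, integrate this system along rays from that point. We get an analytic field $Y$ on the whole ball. The analytic tensor $\mathcal L_Yg_0-k$ vanishes on an open set, hence everywhere on the ball. The extension is unique, since a Killing field vanishing on an open set is zero. The monodromy theorem completes the proof. ∎

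**Lemma 5.1.2.** *Let $g_0$ be extendable. Suppose $k$ is smooth near $\Sigma$ in $M$, solves $Lk=0$ there, and has zero Cauchy data. Then $k=\mathcal L_Xg_0$ near $\Sigma$, with $X|_\Sigma=0$.*

*Proof.* Let $\rho$ be the distance to $\Sigma$. By solving ordinary differential equations along the normal geodesics, subtract a tensor $\mathcal L_Xg_0$ with $X|_\Sigma=0$ so that $k(\partial_\rho,\cdot)=0$ near $\Sigma$. Then $k=\partial_\rho k=0$ on $\Sigma$.

The tangential part of the linearized equation expresses $\partial_\rho^2k$ through $k$, $\partial_\rho k$ and their tangential derivatives. So $k$ vanishes to infinite order on $\Sigma$, and its extension by zero solves $Lk=0$ across $\Sigma$.

By Lemma 5.1.1, near each point of $\Sigma$ there is a unique $Y$ that vanishes outside $M$ and satisfies $\mathcal L_Yg_0=k$. By uniqueness these local fields fit together. ∎

### §5.2: Approximation by global solutions

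**Lemma 5.2.1.** *Let $g_0$ be extendable, and let $\Omega$ be a compact subset of the interior of $M$. Let $q$ be an interior point that can be joined to $\Sigma$ in $M\setminus\Omega$. Suppose $k$ is a distribution, smooth on $M\setminus\{q\}$, such that $f=Lk$ is supported at $q$. Then the 2-jet of $k$ on $\Omega$ is a uniform limit of 2-jets of elements of $\mathcal S$.*

*Proof.* By the Hahn–Banach theorem, it suffices to show that a distribution $\mu$ supported in $\Omega$ that annihilates $\mathcal S$ also annihilates $k$.

The space $\mathcal S$ contains $K$ and all Lie derivatives of $g_0$. So $\mu\perp K$ and $\delta\mu=0$. By (iii), $u=\Gamma\mu$ satisfies $Lu=\mu$ and $b'(u)=0$.

By (2.1.2), $(p'(u),b'(z))=0$ for all smooth $z\in Z$. By (ii), $p'(u)\in\mathcal C$. After subtracting an element of $K$ from $u$, we may therefore assume that $u$ has zero Cauchy data.

Lemmas 5.1.2 and 5.1.1 now show that $u=\mathcal L_Yg_0$ near $q$, for some $Y$. The singular supports of $u$ and $k$ are disjoint, so (2.1.2) applies to them and gives
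$$\langle\mu,k\rangle=\langle u,f\rangle=\langle\mathcal L_Yg_0,f\rangle=0,$$
since $\delta f=\delta Lk=0$. ∎

### §5.3: Regular zeros of quadratic maps

**Lemma 5.3.1.** *Let $\mathcal V$ be a real vector space and $Q:\mathcal V\times\mathcal V\to\mathbb R^d$ a symmetric bilinear map. Write $Q(x)=Q(x,x)$. Suppose that, for each nonzero linear functional $\ell$ on $\mathbb R^d$, the form $\ell\circ Q$ is negative definite on subspaces of arbitrarily large dimension. Then there are a finite dimensional subspace $E\subset\mathcal V$ and $x\in E$ with $Q(x)=0$ and $Q(x,E)=\mathbb R^d$.*

*Proof.* We use induction on $d$, the case $d=0$ being trivial. For $\mathcal V_1\subset\mathcal V$ of finite codimension, let $C(\mathcal V_1)$ be the closure of $\{Q(x):x\in\mathcal V_1\}$. Let $C$ be the intersection of all these closed cones.

The cone $C$ is convex. Indeed, given $c_1,c_2\in C$ and $\mathcal V_1$, choose $x_1\in\mathcal V_1$ with $Q(x_1)$ near $c_1$. Then choose $x_2\in\mathcal V_1$ with $Q(x_1,x_2)=0$ and $Q(x_2)$ near $c_2$. The value $Q(x_1+x_2)$ is near $c_1+c_2$.

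If $C$ contained no line, some $\ell\ne0$ would be positive on $C\setminus\{0\}$. By compactness of the unit sphere, $\ell\ge0$ on some $C(\mathcal V_1)$, contrary to the hypothesis. So the subspace $J=C\cap(-C)$ is nonzero.

Apply the inductive hypothesis to $Q$ modulo $J$. We get a finite dimensional $E_0$ and $x_0\in E_0$ with $Q(x_0)\in J$ and $Q(x_0,E_0)+J=\mathbb R^d$. Let $c_1,\dots,c_N$ consist of a basis of $J$ together with its negatives. The map
$$(x,t)\mapsto Q(x)+\sum_it_ic_i,\qquad (x,t)\in E_0\times(0,\infty)^N,$$
has a zero with $x=x_0$, at which its differential is surjective. Such a zero persists when the $c_i$ are moved slightly.

Since $c_i\in C$, we can choose $x_1,\dots,x_N$ successively with $Q(x_i)$ near $c_i$, with $Q(x_i,E_0)=0$, and with $Q(x_i,x_l)=0$ for $l<i$. Let $(x,t)$ be the zero obtained when each $c_i$ is replaced by $Q(x_i)$. Then $x+\sum_i\sqrt{t_i}\,x_i$ is the required point, with $E$ spanned by $E_0$ and the $x_i$. ∎
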